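\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\pt}{\mathrm{pt}}

\numberwithin{equation}{section}

\newcounter{spec}
\newenvironment{thlist}{\begin{list}{\rm{(\roman{spec})}}%
{\usecounter{spec}\labelwidth=20pt\itemindent=0pt\labelsep=10pt}}%
{\end{list}}

\newtheorem{Th}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{Nonsingular forms and cohomological dimension}
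\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether a $C_i$ field has cohomological dimension $\le i$. We show that the answer is negative for every $i\ge 1$ if the $C_i$ condition is imposed only on smooth complete intersections. The reason is that, at primes $l\ge 5$, these varieties split no nonzero class of degree $i+1$.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{kahn}, Kahn reformulates the norm residue isomorphism theorem \cite{voe} in the hope of a proof with lighter machinery. One of the heaviest pieces of that machinery is the construction of norm varieties. At the prime $2$ it is simple: a symbol in $K_n^M/2$ is split by a smooth quadric of dimension $2^{n-1}-1$. At an odd prime $l$, a smooth hypersurface of degree $l$ and dimension $l^{n-1}-1$ still has the characteristic numbers required of a norm variety. Can such a hypersurface, or a comparable one of higher degree, split a symbol?

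The same problem lies behind a question of Serre \cite[II, \S 4.5]{serre}. Recall that a field $F$ is $C_i$ if every form of degree $d$ in more than $d^i$ variables over $F$ has a nontrivial zero. Does this imply $\cd_l(F)\le i$ for all primes $l$? By the norm residue theorem, what is at stake is whether symbols of degree $i+1$ can be killed by solving such equations. The answer is yes for $l=2$, thanks to Pfister forms, and for $i\le 2$, thanks to reduced norms and \cite{ms82}. Krashen and Matzri \cite{krm} settled the case $l=3$, $i\le 4$, and obtained in general a bound of the order of $i\log_2 l$. We prove that nonsingular equations never suffice when $l\ge 5$.

\begin{Th}\label{T1} Let $i\ge 1$ and let $l\ge 5$ be a prime number. Every field $k$ of characteristic $0$ has an extension $F$ with the following properties:
\begin{thlist}
\item Every smooth complete intersection of multidegree $(d_1,\dots,d_r)$ in $\P^N_F$, with $d_1^i+\dots+d_r^i\le N$, has a rational point. In particular, every nonsingular form of degree $d$ in more than $d^i$ variables over $F$ has a nontrivial zero.
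\item The map $K_m^M(k)/l\to K_m^M(F)/l$ is injective for $m\le i+1$.
\item $\cd(F)\le i+1$.
\end{thlist}
For $k=\C(t_1,\dots,t_{i+1})$, one gets a field satisfying {\rm (i)} with $\cd_l(F)=i+1$.
\end{Th}

This follows from a theorem on function fields.

\begin{Th}\label{T2} Let $l$ be an odd prime, $n\ge 2$, and $k$ a field of characteristic $0$. Let $X\subset \P^N_k$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ and of dimension $D>0$. Write $q_j$ for the largest power of $l$ dividing $d_j$, and put
\[e=\sum_{j=1}^r (q_j^{n-1}-1).\]
Suppose that $D\ge e$ if $l\ge 5$, and that $D>e$ if $l=3$. Then
\[K_m^M(k)/l\to K_m^M(k(X))/l\]
is injective for all $m\le n$.
\end{Th}

In particular, the question in the first paragraph has a negative answer for all $l\ge 5$ and $n\ge 2$. Smoothness cannot be dropped in Theorem \ref{T2}, nor can the restrictions at $2$ and $3$: see Remark \ref{r5}.

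The new case is $m=n\ge 3$. For $n=2$ one can use the Lefschetz theorem for Picard groups. The case $m<n$ is within reach of the degree formulas of Rost and Levine--Morel \cite{lm}, because a linear section of $X$ has a nonzero class in the Morava $K$-theory $K(n-1)$. For $m=n$ such an argument cannot work, since the norm variety of a symbol of degree $n$ also has a nonzero class there. We distinguish $X$ from a norm variety by products. Rost found on the latter a class $\eta$, none of whose powers $\eta,\dots,\eta^{l-1}$ is defined over $k$. On the other hand, every class on $X$ is defined over $k$ modulo an ideal of cube zero. We show that these two facts, together with the nonvanishing above, exclude a correspondence of degree prime to $l$ from $X$ to the norm variety.

The computations of \S \ref{s3} adapt those of Rost \cite{rost} and Karpenko--Merkurjev \cite{km} for Chow groups. The cobordism of Rost motives was studied by Vishik and Yagita \cite{vy,yagita}, and the relation between $K(n-1)$ and classes of degree $n$ is a theme of Sechin--Semenov \cite{ss}. The reduction to symbols comes from \cite{ovv}, and the tower of \S \ref{s6} is modelled on Merkurjev's \cite{mer}.

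These results use the norm residue theorem and do not give a new proof of it. They also leave open Serre's question as he posed it, with singular forms allowed. Indeed, for $i\le 2$ a field with $\cd_l(F)=i+1$ is not $C_i$; for $i\ge 3$, I do not know whether the field of Theorem \ref{T1} can be chosen $C_i$. What the theorem shows is that a positive answer would have to use singular forms, for every $i$ and every $l\ge 5$.

Throughout, $l$ is an odd prime and all fields have characteristic $0$. In \S\S \ref{s1}--\ref{s5} we fix $n\ge 2$ and put
\[\delta=l^{n-1}-1,\qquad b=\delta/(l-1),\]
so that $0<b<\delta$.

\section{Norm varieties and reduction to symbols}\label{s1}

We shall use the following results.

\begin{thm}\label{tnorm} Suppose that $\mu_l\subset k$, and let $s\in K_n^M(k)/l$ be a nonzero symbol. There is a smooth, projective, geometrically connected $k$-variety $Y$ of dimension $\delta$ such that:
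\begin{thlist}
\item For any extension $K/k$, one has $s_K=0$ if and only if $Y_K$ has a closed point of degree prime to $l$.
\item There are classes $\rho\in CH^b(Y\times Y)/l$ and $H\in CH^b(Y_{k(Y)})/l$ with
\[\rho_{k(Y)}=1\times H-H\times 1,\qquad \deg(H^{l-1})\ne 0\in \F_l.\]
\item The kernel of $K_m^M(k)/l\to K_m^M(k(Y))/l$ is generated by $s$ if $m=n$, and is $0$ if $m<n$.
\end{thlist}
\end{thm}

Here $Y$ is a standard norm variety. For (i), see \cite{sj} and \cite{km}. The class $\rho$ in (ii) is Rost's special correspondence \cite{rost}, \cite[Appendix SC]{km}. For (iii), Merkurjev and Suslin prove in \cite[Th. 2.1]{ms10} that a class of degree $n$ which vanishes over all splitting fields of $s$ is a multiple of $s$. By (i), specialisation and transfer, this applies to any class vanishing over $k(Y)$. The case $m<n$ follows by multiplying with $\{t_1,\dots,t_{n-m}\}$ over $k(t_1,\dots,t_{n-m})$ and taking residues.

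\begin{lemma}[cf. \protect{\cite{ovv}}]\label{lsymb} Let $\alpha\in K_n^M(k)/l$ be nonzero. There is a finitely generated extension $k'/k$, containing $\mu_l$, such that $\alpha_{k'}$ is a nonzero symbol.
\end{lemma}

\begin{proof} Consider the finitely generated extensions $k'\supset \mu_l$ with $\alpha_{k'}\ne 0$; by transfer, $k(\mu_l)$ is one of them. Choose such a $k'$ and an expression $\alpha_{k'}=s_1+\dots+s_t$ as a sum of symbols, with $t$ as small as possible. Then $s_t\ne 0$; let $Y$ be its norm variety. Over $k'(Y)$ the class $\alpha$ is a sum of $t-1$ symbols, hence is $0$ by minimality. By Theorem \ref{tnorm} (iii), $\alpha_{k'}$ is a multiple of $s_t$, hence a symbol.
\end{proof}

\section{Rational classes in Morava $K$-theory}\label{s2}

In \S\S \ref{s2}--\ref{s4}, $k$ is a finitely generated subfield of $\C$. For a smooth projective $k$-variety $W$, put
\[h^j(W)=K(n-1)^{2j}(W(\C)),\]
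where $K(n-1)$ is topological Morava $K$-theory at $l$, with its usual complex orientation \cite{ravenel}. Thus $h^*(W)$ is a commutative graded algebra over
\[\Lambda=\F_l[v,v^{-1}],\qquad \deg v=-\delta.\]
There are pull-backs, push-forwards and Chern classes, which satisfy the projection formula and transversal base change. The formal group law has $l$-series
\begin{equation}\label{eq2.1}
[l](T)=vT^{l^{n-1}}.
\end{equation}

We write $\langle x\rangle\in \Lambda$ for the push-forward of $x\in h^j(W)$ to the point. It has degree $j-\dim W$, so it vanishes unless $j\equiv \dim W\pmod\delta$. If $W(\C)$ is connected, $\pt\in h^{\dim W}(W)$ denotes the class of a complex point; one has $\langle\pt\rangle=1$.

Let $\Omega^*$ be algebraic cobordism, and let $\LL$ be the Lazard ring, graded in degrees $\le 0$.

\begin{thm}[\protect{\cite[\S 1.2, Th. 4.4.7]{lm}}]\label{tlm} Let $W$ be smooth and projective.
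\begin{thlist}
\item There are graded ring homomorphisms $\Omega^*(W)\to \Omega^*(W_\C)\to h^*(W)$ commuting with pull-backs, push-forwards and Chern classes.
\item Choose a resolution $\tilde Z$ of each integral closed subvariety $Z\subseteq W$. The classes $[\tilde Z\to W]$ generate the $\LL$-module $\Omega^*(W)$.
\item The map $\Omega^*(W)\to CH^*(W)$ is onto, with kernel $\LL^{<0}\Omega^*(W)$.
\end{thlist}
Statements {\rm (ii)} and {\rm (iii)} also hold over $\C$.
\end{thm}

Let $R^*(W)\subseteq h^*(W)$ be the $\Lambda$-span of the image of $\Omega^*(W)$. We call its elements \emph{rational}. They are stable under products, and under pull-back and push-forward along $k$-morphisms.

Let $G^c(W)\subseteq h^*(W)$ be the $\Lambda$-span of the image of $\Omega^{\ge c}(W_\C)$. Then $G^cG^{c'}\subseteq G^{c+c'}$, and $G^c$ is stable under pull-backs and under push-forwards between varieties of the same dimension. By Theorem \ref{tlm} (ii), if $W(\C)$ is connected we have
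\begin{equation}\label{eq2.2}
G^{\dim W}(W)=\Lambda\cdot\pt,\qquad G^c(W)=0\quad\text{for } c>\dim W.
\end{equation}

\section{The special correspondence, after Rost}\label{s3}

Suppose that $\mu_l\subset k$, and let $s,Y,\rho,H$ be as in Theorem \ref{tnorm}. Extend the inclusion $k\subset \C$ to $k(Y)$. By Theorem \ref{tlm} (iii), we may lift $\rho$ to $\Omega^b(Y\times Y)$ and $H_\C$ to $\Omega^b(Y_\C)$. Let
\[\omega\in R^b(Y\times Y),\qquad \eta\in h^b(Y)\]
be the images of these lifts, and put $u=\deg(H^{l-1})\in \F_l^*$. Since $\eta\in G^b(Y)$, we have
\begin{equation}\label{eq3.1}
\eta^{l-1}=u\cdot \pt\ne 0,\qquad \eta^l=0.
\end{equation}
Nonzero homogeneous elements of $\Lambda$ are invertible, so \eqref{eq3.1} implies that $1,\eta,\dots,\eta^{l-1}$ are linearly independent over $\Lambda$. For degree reasons it also gives, for $j\ge 1$,
\begin{equation}\label{eq3.2}
\langle\eta^j\rangle=\begin{cases} u&\text{if $j=l-1$}\\ 0&\text{otherwise.}\end{cases}
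\end{equation}

Write $\eta_1=\eta\times 1$ and $\eta_2=1\times \eta$. The map $\LL\to \Lambda$ kills $l$, as well as $\LL^{-a}$ for $0<a<\delta$. Hence Theorems \ref{tnorm} (ii) and \ref{tlm} (iii) give $\omega\equiv \eta_2-\eta_1$ modulo $G^{b+\delta}$. It follows that
\begin{equation}\label{eq3.3}
\omega^a\equiv(\eta_2-\eta_1)^a \pmod{G^{ab+\delta}(Y\times Y)}\qquad (a\ge 1).
\end{equation}

\begin{lemma}\label{l3.1} For $1\le j\le l-1$, one has $p_{2*}(\eta_1^j\,\omega^{l-j})=c_j\eta$ with $c_j\in \F_l^*$.
\end{lemma}

\begin{proof} Put $a=l-j$. As $lb+\delta>2\delta$, \eqref{eq3.3} and \eqref{eq2.2} give
\[\eta_1^j\,\omega^a=\eta_1^j(\eta_2-\eta_1)^a=\sum_{m=0}^a(-1)^{a-m}\binom am\eta_1^{l-m}\eta_2^m.\]
By \eqref{eq3.2}, only the term $m=1$ survives under $p_{2*}$. Thus $c_j=(-1)^{a-1}au$.
\end{proof}

\begin{lemma}\label{l3.2} None of $\eta,\eta^2,\dots,\eta^{l-1}$ is rational.
\end{lemma}

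\begin{proof} If one of them is, so is $\eta$ by Lemma \ref{l3.1}, and hence so is $\eta^{l-1}$. By Theorem \ref{tlm} (ii), $R^\delta(Y)$ is spanned over $\F_l$ by $v^{-1}\cdot 1$ and the classes of the closed points of $Y$. These points have degree divisible by $l$, by Theorem \ref{tnorm} (i), so their classes vanish in $h^*(Y)$. Thus $\eta^{l-1}\in \F_lv^{-1}$. This is absurd, since $\eta^{l-1}$ is nonzero and nilpotent.
\end{proof}

\begin{lemma}\label{l3.3} Let $X$ be a smooth, projective, geometrically connected $k$-variety such that $s_{k(X)}=0$. Let $\fm\subset h^*(X)$ be the kernel of the restriction to a point $o\in X(\C)$. Then there is a class $\sigma\in R^b(X\times Y)$ of the form
\[\sigma=\sum_{j=0}^{l-1}a_j\times \eta^j,\qquad a_j\in h^{(1-j)b}(X),\]
with $a_1-1\in \fm$ and $a_j\in \fm$ for $j\ne 1$.
\end{lemma}

\begin{proof} By Theorem \ref{tnorm} (i), $Y_{k(X)}$ has a closed point of degree prime to $l$. Resolving its closure in $X\times Y$, we get a smooth projective $X'$ with morphisms $f:X'\to X$ and $g:X'\to Y$, where $f$ is generically finite of degree prime to $l$. Put
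\[\gamma=(f\times 1)_*(g\times 1)^*\omega\in R^b(X\times Y).\]
By \eqref{eq3.3},
\[\gamma\equiv f_*(1)\times \eta-f_*g^*\eta\times 1\pmod{G^{b+\delta}(X\times Y)}.\]
Restrict to $\{o\}\times Y$. The class $f_*(1)$ restricts to $\deg f$, as one sees by moving $o$ to a general point. The class $f_*g^*\eta$ restricts to $0$, since $\Lambda$ vanishes in degree $b$. Finally, $G^{b+\delta}(Y)=0$. Therefore $\gamma|_{\{o\}\times Y}=(\deg f)\eta$.

We now compose with the correspondence $\omega^{l-1}$: using the projections from $X\times Y\times Y$, put
\[\sigma'=p_{13*}(p_{12}^*\gamma\cdot p_{23}^*\omega^{l-1})\in R^b(X\times Y).\]
By \eqref{eq3.3}, \eqref{eq2.2} and \eqref{eq3.1}, $\omega^{l-1}$ differs from $(\eta_2-\eta_1)^{l-1}$ by a $\Lambda$-multiple of $\eta_1^{l-1}\eta_2^{l-1}$. It is thus a polynomial in $\eta_1,\eta_2$, and the projection formula shows that $\sigma'$ has the form $\sum a'_j\times \eta^j$. By base change and Lemma \ref{l3.1},
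\[\sigma'|_{\{o\}\times Y}=(\deg f)\,p_{2*}(\eta_1\omega^{l-1})=(\deg f)c_1\eta.\]
Take $\sigma=((\deg f)c_1)^{-1}\sigma'$. The conditions on the $a_j$ follow from the linear independence of the $\eta^j$.
\end{proof}

\section{A criterion for injectivity}\label{s4}

\begin{prop}\label{p4} Let $X$ be a smooth, projective, geometrically connected variety over a finitely generated field $k\subset \C$. Suppose that there are a homogeneous ideal $J\subset h^*(X)$ and a homogeneous rational class $x\in R^*(X)$ such that
\begin{thlist}
\item $h^*(X)=R^*(X)+J$;
\item $xJ^{l-1}=0$;
\item $\langle x\rangle\ne 0$.
\end{thlist}
Then $K_n^M(k)/l\to K_n^M(k(X))/l$ is injective.
\end{prop}

\begin{proof} Suppose not. Any finitely generated extension of $k$ embeds in $\C$ over $k$. Passing to such an extension leaves $h^*(X)$ unchanged and can only enlarge $R^*(X)$, so it preserves the hypotheses. By Lemma \ref{lsymb}, we may therefore assume that $\mu_l\subset k$ and that $k(X)$ splits a nonzero symbol $s$. We use the notation of \S \ref{s3}. Multiplying $x$ by a unit of $\Lambda$, we may also assume that $\langle x\rangle=1$, so that $x$ has degree $\dim X$.

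We first show that there is a rational class $\tau\in R^b(X\times Y)$ of the form
\begin{equation}\label{eq4.1}
\tau=1\times \eta+\sum_{j=0}^{l-1}w_j\times \eta^j,\qquad w_j\in J.
\end{equation}
Let $B=h^*(X)/J$ and $C=B[t]/(t^l)$, with $\deg t=b$. Let $P=\sum a_jt^j\in C$, where the $a_j$ are as in Lemma \ref{l3.3}. Then $P\equiv t$ modulo $\fm C$. The ideal $\fm$ is nilpotent, because $X(\C)$ is a connected finite complex. Hence $1,P,\dots,P^{l-1}$ is a basis of the $B$-module $C$. By (i), we can thus write
\[t=\sum_{j=0}^{l-1} z_jP^j\quad\text{in } C,\qquad z_j\in R^{(1-j)b}(X).\]
Since $\eta^l=0$, the class $\tau=\sum (z_j\times 1)\sigma^j$ has the form \eqref{eq4.1}.

For $0\le j\le l-1$, put
\[y_j=p_{Y*}\bigl((x\times 1)\tau^j\bigr)\in R^{jb}(Y).\]
Then $y_0=1$. By \eqref{eq4.1} and the projection formula, each $y_j$ belongs to $\Lambda[\eta]$. If $1\le j\le l-2$, the degree $jb$ part of $\Lambda[\eta]$ is $\F_l\eta^j$, because $\deg v=-(l-1)b$. Lemma \ref{l3.2} therefore gives
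\[y_1=\dots=y_{l-2}=0.\]

On the other hand, $(x\times 1)(\tau-1\times \eta)^{l-1}=0$ by (ii) and \eqref{eq4.1}. Expanding and applying $p_{Y*}$, we get
\[0=\sum_{j=0}^{l-1}\binom{l-1}{j}(-\eta)^{l-1-j}y_j=\eta^{l-1}+y_{l-1}.\]
So $\eta^{l-1}$ is rational, which contradicts Lemma \ref{l3.2}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s5}

As $D>0$, the variety $X$ is geometrically connected, which settles the case $m\le 1$. The integer $e$ is a nondecreasing function of $n$, so it is enough to treat $m=n$. A nonzero class in the kernel, together with $X$ and the relations expressing that the class vanishes over $k(X)$, descends to a finitely generated subfield of $k$. We may thus assume that $k$ is finitely generated and contained in $\C$.

Let $\xi=c_1(\sO(1))\in R^1(X)$. Choose a finite cell structure on $X(\C)$, and let $S^a\subseteq h^*(X)$ be the kernel of the restriction to the $(a-1)$-skeleton. This is the filtration of the Atiyah--Hirzebruch spectral sequence. One has $S^aS^{a'}\subseteq S^{a+a'}$ and $\xi\in S^2$, and $S^a=0$ for $a>2D$. We check the hypotheses of Proposition \ref{p4} for
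\[J=S^D,\qquad x=\xi^{D-e}.\]

(i) The module $S^a/S^{a+1}$ is a subquotient of $H^a(X(\C),\F_l)\otimes \Lambda$. Let $a<D$. By the Lefschetz theorem, $H^a(X(\C),\F_l)$ is $0$ if $a$ is odd, and is generated by a power of the hyperplane class if $a$ is even. In the latter case this generator is a permanent cycle, represented by $\xi^{a/2}$. Hence $h^*(X)=\Lambda[\xi]+S^D$.

(ii) We have $xJ^{l-1}\subseteq S^{2(D-e)+(l-1)D}$. This vanishes as soon as $(l-1)D>2e$, which holds under our hypotheses, both for $l\ge 5$ and for $l=3$.

(iii) By \eqref{eq2.1}, the $d_j$-series of the formal group law is
\[[d_j](T)=\lambda_jT^{q_j^{n-1}}+\text{higher terms},\qquad \lambda_j=\frac{d_j}{q_j}\,v^{(q_j^{n-1}-1)/\delta}\in \Lambda^\times.\]
Since $X$ is the zero locus of a transversal section of $\bigoplus_j\sO(d_j)$, its class in $h^*(\P^N)=\Lambda[\xi]/(\xi^{N+1})$ is $\prod_j[d_j](\xi)$. Moreover,
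\[D-e+\sum_j q_j^{n-1}=D+r=N.\]
The push-forward of $x$ to $\P^N$ is therefore $\lambda_1\cdots\lambda_r\,\xi^N$, and $\langle x\rangle=\lambda_1\cdots\lambda_r\ne 0$.\qed

\begin{rk}\label{r5} Here are three examples with $D=e$ where the conclusion fails.

a) For $l=2$, a Pfister neighbour of dimension $2^{n-1}+1$ defines a smooth quadric which splits the corresponding symbol of degree $n$.

b) Let $l=3$ and $n=2$. The reduced norm of a division symbol algebra of degree $3$, restricted to a general $4$-dimensional subspace, defines a smooth cubic surface which splits the algebra.

c) Let $n=3$, and let $A$ be the symbol algebra $(a_1,a_2)$ of degree $l$. The projective hypersurface $\Nrd_A(x)=a_3z^l$ has dimension $l^2-1$ and splits $\{a_1,a_2,a_3\}$ \cite{ms82}. It is singular.
\end{rk}

\section{End of proof of Theorem \ref{T1}}\label{s6}

Let $K$ be a field containing $\mu_l$. Consider the extensions of $K$ of the following three types:
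\begin{itemize}
\item $K(X)$, for $X$ a complete intersection as in Theorem \ref{T1} (i);
\item $K(Y)$, for $Y$ the norm variety of a nonzero symbol of degree $i+2$;
\item finite extensions of degree prime to $l$.
\end{itemize}
Each of them induces an injection on $K_m^M/l$ for $m\le i+1$. For the first type, this is Theorem \ref{T2} with $n=i+1$, because
\[D=N-r\ge \sum_j(d_j^i-1)\ge e.\]
(If $D=0$, then all $d_j$ equal $1$ and $K(X)=K$.) For the second type it is Theorem \ref{tnorm} (iii), and for the third it follows by transfer. Injectivity passes to compositions and to increasing unions.

Well-order the set consisting of the complete intersections over $K$ as in Theorem \ref{T1} (i) and of the symbols in $K_{i+2}^M(K)/l$. Run through it by transfinite induction, taking unions at limit ordinals. At a complete intersection, pass to the function field of its base change to the current field. At a symbol which is still nonzero, pass to the function field of a norm variety for it over the current field. Let $K'$ be the resulting field, and let $K^+$ be the fixed field of a pro-$l$ Sylow subgroup of its absolute Galois group.

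Now put $F_0=k(\mu_l)$, $F_{j+1}=F_j^+$ and $F=\bigcup_j F_j$. Property (ii) holds by the above and by transfer from $F_0$ to $k$. A complete intersection over $F$ as in (i) is defined over some $F_j$, and has a point over $F_{j+1}$. This proves (i).

In the same way, $K_{i+2}^M(F)/l=0$, hence $H^{i+2}(F,\Z/l)=0$ by the norm residue theorem \cite{voe}. An irreducible polynomial over $F$ has its coefficients in some $F_j$ with $j\ge 1$, so its degree is a power of $l$. The absolute Galois group of $F$ is thus a pro-$l$ group, and (iii) follows from \cite[I, \S 4.1]{serre}.

Finally, if $k=\C(t_1,\dots,t_{i+1})$, the symbol $\{t_1,\dots,t_{i+1}\}$ is nonzero modulo $l$, as its iterated residue shows. By (ii) and \cite{voe}, $H^{i+1}(F,\Z/l)\ne 0$. Hence $\cd_l(F)=i+1$.\qed

\begin{rk} Property (i) also covers some singular forms. Let $f$ be a form of degree $d$ over $F$, and let $c$ be the codimension of the common zero locus of its partial derivatives. By Bertini's theorem, $f$ is nonsingular on a general subspace of dimension $c$. It therefore has a nontrivial zero whenever $c>d^i$.
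\end{rk}

\end{document}
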